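\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathscr{R}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\TM}{\mathsf{M}}

\begin{document}

\title{The Rate Region of a Simple Network with Receiver Side Information is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A transmitter describes two memoryless sources over the Gray-Wyner network, and each of two receivers must recover one source with the help of its own side information. Timo, Grant, Chan and Kramer gave single-letter inner and outer bounds for the achievable rate region. We show that the gap between such bounds cannot be closed. There are fixed finite alphabets on which no finite-letter formula with bounded auxiliary alphabets gives the minimum sum rate, and there are fixed finite alphabets on which no algorithm can approximate it. Both results also hold for the two-receiver Heegard-Berger problem.
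\end{abstract}

\section{Introduction}

A network source coding problem is regarded as solved when its achievable rate region $\RR$ has a description that can be evaluated. The usual description is an optimization over a few auxiliary random variables with bounded alphabets. Whether such a description must exist is an old question~\cite{Korner}.

We study this question for the network of Gray and Wyner~\cite{GW}, in which a transmitter reaches two receivers through one public channel and two private channels. Timo, Grant, Chan and Kramer~\cite{TGCK} added side information at the receivers, bounded $\RR$ from both sides, and solved three special cases. Shayevitz and Wigger~\cite{SW} enlarged the inner bound. Timo, Oechtering and Wigger~\cite{TOW} found the minimum sum rate under a conditionally less noisy hypothesis, and Benammar and Zaidi~\cite{BZ} found $\RR$ when one source is part of the other. The general case has remained open, even without the private channels, where it is a lossless version of the problem of Heegard and Berger~\cite{HB}.

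We prove that the general case has no solution of the usual kind. We construct sources whose minimum sum rate is at least $H(X|U)+H(Y|X,V)$, and we determine exactly when equality holds. This gives two families of sources, each on fixed alphabets.
\begin{itemize}
\item The first depends polynomially on a parameter $\tau\in[0,1]$. Equality holds if and only if $\tau\in\{0,1,\frac12,\frac13,\ldots\}$. This rules out every finite-letter formula (Theorem~\ref{thm:formula}).
\item The second is indexed by Turing machines. Equality holds if and only if the machine halts. This rules out every approximation algorithm (Theorem~\ref{thm:halt}).
\end{itemize}
The second result uses the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}. The first does not.

Earlier negative results are of two kinds. Particular single-letter inner bounds for other problems are now known to be loose, including Marton's~\cite{HLL} and that of Zhang and Berger~\cite{ZB}. Such examples leave room for a better formula. Network coding is undecidable when the network is part of the input~\cite{Li1}, whereas our network and alphabets are fixed. In the other direction, Li~\cite{Li2} describes many capacity regions by first-order formulas whose auxiliary variables have no cardinality bounds. We do not exclude descriptions of that type. Definability arguments were brought to entropy regions in~\cite{GMM}, and an undecidability result at fixed size is known for quantum correlations~\cite{FMS}.

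Section~\ref{sec:problem} reviews the problem. Section~\ref{sec:source} builds a source from any system of local constraints on permutations. Sections~\ref{sec:outer} and~\ref{sec:inner} prove outer and inner bounds for these sources. Section~\ref{sec:families} derives the two families, and Section~\ref{sec:conclusion} concludes.

\section{The Gray-Wyner Problem with Side Information}\label{sec:problem}

Let $(X_i,Y_i,U_i,V_i)$, $i=1,2,\ldots$, be i.i.d. with law $Q$ on finite alphabets. A code of length $n$ maps $(X^n,Y^n)$ to indices $(M_0,M_1,M_2)$. The $x$-receiver estimates $X^n$ from $(M_0,M_1,U^n)$, and the $y$-receiver estimates $Y^n$ from $(M_0,M_2,V^n)$. The region $\RR$ consists of the rate triples $(R_0,R_1,R_2)$, in bits per letter, that can be approached with vanishing error probability. Put
\[
R(Q)\triangleq\min\{R_0+R_1+R_2:(R_0,R_1,R_2)\in\RR\},\qquad
R^*(Q)\triangleq H(X|U)+H(Y|X,V).
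\]
Private indices can be moved to the public channel, so $R(Q)$ is also the least $R_0$ with $(R_0,0,0)\in\RR$. We need only the following case of the known inner bound.

\begin{lemma}[{\cite[Thm.~2]{TGCK}}]\label{lem:inner}
If $W$ is a function of $(X,Y)$, then
\[
R(Q)\le\max\{H(W|U),H(W|V)\}+H(X|W,U)+H(Y|W,V).
\]
\end{lemma}

Applied to blocks of $k$ letters, the lemma bounds $kR(Q)$.

We write $[n]=\{1,\ldots,n\}$. Statements containing $o(\cdot)$ refer to sequences of objects, and an event holds \emph{with high probability} (w.h.p.) if its probability is $1-o(1)$.

\section{Sources Built from Local Rules}\label{sec:source}

\subsection{Local Rules}

Fix a finitely generated free group with identity $e$, and a ball $K$ about $e$ of radius at least one. Fix a finite set $C$ of \emph{colors}, and give each color a \emph{mark} in a finite set $\Lambda$. A \emph{structure} is a nonempty finite set $S$ with an action of the group and a coloring $\kappa:S\to C$. The \emph{view} at $i\in S$ is
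\[
\big((\kappa(wi))_{w\in K},\ \{w\in K:wi=i\}\big).
\]
A \emph{local rule} is a list of allowed views. A point is \emph{good} if its view is allowed.

\begin{definition}
A distribution $\nu$ on $\Lambda$ is \emph{realizable} if there is a sequence of structures in which the fraction of good points tends to one and the frequencies of the marks tend to $\nu$.
\end{definition}

\begin{lemma}\label{lem:round}
Let $\sigma_w:S\to S$, $w\in K$, be maps. Suppose that at all but $o(|S|)$ points we have $\sigma_e(i)=i$, and $\sigma_{w'w}(i)=\sigma_{w'}(\sigma_w(i))$ whenever $w,w',w'w\in K$. Then there is an action on $S$ such that $wi=\sigma_w(i)$ for all $w\in K$ at all but $o(|S|)$ points.
\end{lemma}

\begin{IEEEproof}
For a generator $w$, the map $\sigma_w$ is injective on the set where $\sigma_{w^{-1}}(\sigma_w(i))=i$. This set misses $o(|S|)$ points. Extend $\sigma_w$ from it to a permutation. The inverse permutation agrees with $\sigma_{w^{-1}}$ on the image of that set. Now use induction on word length.
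\end{IEEEproof}

\subsection{Two Couplings}

Let $m\ge9$ be odd, let $G=\ZZ_3^m$, and regard $\{\pm1\}^m$ as a subset of $G$. Let $D_0\subset\{\pm1\}^m$ consist of the vectors with an even number of entries $-1$. Form a tree on $[m]$ from three paths of lengths $1$, $2$ and $m-4$ with a common endpoint. This tree has no nontrivial automorphism. Let $D_1\subset D_0$ consist of the $m-1$ vectors that equal $-1$ exactly at the two ends of an edge. Put $D=D_0\setminus D_1$.

A \emph{state} is an element of $G\times D$. We couple two uniform states $\theta=(t,\rho)$ and $\phi=(t',\rho')$ in two ways:
\[
\text{$U$-coupling: }\ t'=t+\rho,\ \rho'=\rho;\qquad
\text{$V$-coupling: }\ t'=t,\ \rho'\text{ independent of }\theta.
\]
Sequences $\theta^n,\phi^n$ are coupled independently, letter by letter. The next lemma says that functions which respect both couplings must read a single letter. Its Fourier argument follows~\cite{FKN,ADFS}.

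\begin{lemma}\label{lem:dictator}
Let $s(\theta^n)$ and $s'(\phi^n)$ take values in $G$, and let $d(\theta^n)$ take values in $D$. Suppose that $s'=s$ w.h.p. under the $V$-coupling, and that $s'=s+d$ w.h.p. under the $U$-coupling. Then there are $j\in[n]$ and $c\in G$ such that, w.h.p., $s=t_j+c$, $d=\rho_j$ and $s'=t'_j+c$.
\end{lemma}

\begin{IEEEproof}
We first prove two properties of $D$.

(D1) \emph{Let $\xi\in G$. As $x$ ranges over $D$, $\langle\xi,x\rangle$ takes both nonzero values if $\xi$ has one nonzero entry, and all three values if $\xi$ has more.} Choose five coordinates containing as much of the support of $\xi$ as possible. Since $2^{m-5}>m-1$, we can fix the other coordinates so that all $16$ completions in $D_0$ lie in $D$. If the support has size at most four, its coordinates vary freely over these completions, and the claim follows. Otherwise we obtain a constant plus a sum of five signs with prescribed product. That sum ranges over $\{5,1,-3\}$ or $\{3,-1,-5\}$, and hence over $\ZZ_3$.

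(D2) \emph{Let $\alpha_1,\ldots,\alpha_m\in[n]\times[m]$ and $\epsilon_k=\pm1$. If $(\epsilon_k\rho_{\alpha_k})_{k\in[m]}\in D$ for all $\rho\in D^n$, then there is a $j$ with $\alpha_k=(j,k)$ and $\epsilon_k=1$ for all $k$.} The product $\prod_k\rho_{\alpha_k}$ is constant on $D^n$, so the factor from each letter is constant on $D$. A product of distinct coordinates is balanced on $D_0$ unless it uses all of them or none, and $|D|>|D_0|/2$. Since $m$ is odd, some $\alpha_k$ occurs an odd number of times. All $m$ coordinates of its letter must then occur. So our map is a signed permutation of the coordinates of one letter. It preserves $D$, hence $D_0$, hence $D_1$. Each coordinate is $-1$ in at most three of the $m-1\ge8$ members of $D_1$, so all signs are $+1$. The permutation is then an automorphism of the tree, and is the identity.

Now write $t\in G^n$ and $\rho\in D^n$ for whole sequences. By fixing a suitable $\rho'$ in the first hypothesis, we find a function $\gamma:G^n\to G$ such that w.h.p. $s=\gamma(t)$ and $s'=\gamma(t')$. By the second hypothesis, w.h.p.
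\begin{equation}\label{eq:hom}
\gamma(t+\rho)-\gamma(t)=d\in D.
\end{equation}
Fix $k\in[m]$ and put $F=\zeta^{\gamma_k}$, where $\zeta$ is a primitive cube root of unity. The identity $1[x=0]=(1+2\operatorname{Re}\zeta^x)/3$ and Parseval's theorem on $\ZZ_3^{nm}$ give
\[
\sum_\xi|\widehat F(\xi)|^2\Pr[\langle\xi,\rho\rangle=0]=\Pr[\gamma_k(t+\rho)=\gamma_k(t)]=o(1).
\]
By (D1), $\Pr[\langle\xi,\rho\rangle=0]\ge|D|^{-2}$ unless $\xi$ has exactly one nonzero entry. Hence $\|F-L\|_2=o(1)$, where $L=\sum_{\alpha\in[n]\times[m]}L_\alpha(t_\alpha)$ is the part of $F$ on frequencies of weight one. The numbers $w_\alpha=\|L_\alpha\|_2^2$ have sum $1-o(1)$.

The $L_\alpha$ are independent, have mean zero and satisfy $|L_\alpha|^2\le3w_\alpha$. So $\|L\|_8$ is bounded, by the Marcinkiewicz-Zygmund inequality. H\"older's inequality gives $\|F-L\|_4=o(1)$, and then $\|F^2-L^2\|_2=o(1)$. The weight-two part of $F^2=\overline F$ has norm $o(1)$. The weight-two part of $L^2$ has squared norm $2\sum_{\alpha\ne\beta}w_\alpha w_\beta$. Therefore some $w_{\alpha_k}$ is $1-o(1)$.

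Thus $\gamma_k$ agrees w.h.p. with a function of $t_{\alpha_k}$. By~\eqref{eq:hom} this function is a permutation of $\ZZ_3$, so it has the form $\epsilon_kt_{\alpha_k}+c_k$. Then $(\epsilon_k\rho_{\alpha_k})_k\in D$ w.h.p. This event involves at most $m$ letters, so it eventually holds for all $\rho$. Apply (D2).
\end{IEEEproof}

The lemma holds for arbitrary sequences of functions, so its error terms are uniform.

\subsection{The Source $Q_\nu$}

Fix a local rule. The set of \emph{pointers} $\PP$ has two symbols $w$ and $\tilde w$ for each $w\in K$. The set of \emph{relations} $\LL\subset\PP^3$ consists of
\begin{equation}\label{eq:relations}
(w,w',w'w)\ \text{ for }w,w',w'w\in K;\qquad (w,\tilde e,\tilde w)\ \text{ for }w\in K;\qquad(\tilde e,e,e).
\end{equation}
The source will force a code of rate $R^*$ to assign a target letter $\sigma_p(i)$ and an offset $c_p(i)\in G$ to each letter $i$ and pointer $p$. Each relation $\ell=(p,q,r)$ will force
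\begin{equation}\label{eq:compose}
\sigma_r(i)=\sigma_q(\sigma_p(i)),\qquad c_r(i)=c_q(\sigma_p(i)).
\end{equation}
The targets will define a group action, and the offsets will carry the colors.

Choose $m$ so large that $C\times[|K|]$ can be identified with a subset of $G$, and that $D$ contains distinct elements $\delta_0$ and $\delta_\ell$, $\ell\in\LL$.

\begin{definition}
For $s\in G^\PP$ put $\mu_w=s_{\tilde w}-s_w$. For $\lambda\in\Lambda$, call $s$ \emph{$\lambda$-admissible} if
\begin{itemize}
\item each $\mu_w$ lies in $C\times[|K|]$, with first component $\kappa_w$, say;
\item $s_w=s_e$ whenever $\mu_w=\mu_e$; and
\item $((\kappa_w)_{w\in K},\{w:\mu_w=\mu_e\})$ is an allowed view, and $\kappa_e$ has mark $\lambda$.
\end{itemize}
\end{definition}

\subsubsection{The sources}
Both $X$ and $Y$ contain the same mark $Z\sim\nu$. The rest of each source is a list of \emph{items}. An item consists of three bits, and all these bits are uniform, independent of each other and independent of $Z$. The state $\theta$ either \emph{hides} or \emph{shows} each item of $X$, and $\phi$ does the same for $Y$. The table lists the items. Its indices range over $s\in G^\PP$, $d\in D^\PP$, $p\in\PP$, $\ell\in\LL$ and $c\in G$.
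\[
\begin{array}{c|l|l}
\text{source}&\text{item}&\text{hidden exactly when}\\\hline
X&x_{s,d}\ \text{(the $x$-\emph{tags})}&t=s_e\\
X&x^p_{s,d}&(t,\rho)=(s_p,d_p)\\\hline
Y&y_s\ \text{(the $y$-\emph{tags})}&\text{always}\\
Y&y^p_s&t'=s_p\\
Y&u^\ell_1,\ u^\ell_2,\ u^\ell_3&\text{always}\\
Y&v^\ell_1&\rho'=\delta_\ell\\
Y&v^\ell_2&\rho'\ne\delta_\ell\\
Y&z^\ell_{1,c}&t'+c=0\\
Y&z^\ell_{2,c}&t'+c\ne0
\end{array}
\]
The following disjoint sets of items are \emph{bundles}: the set of $x$-tags, the set of $y$-tags, and $\{u_1^\ell,u_2^\ell,u_3^\ell\}$ for each $\ell$. The \emph{parity} of a bundle is the modulo-two sum of all its bits. Let $a$ be the parity of the $x$-tags, and let $b$ be the vector of parities of the bundles of $Y$.

\subsubsection{The tests}
The tag $x_{s,d}$ forms a \emph{$U$-pair} with every $y_{s'}$ such that $s'\ne s+d$. For each $\ell=(p,q,r)$ it also forms a $U$-pair with
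\[
u_1^\ell\ \text{ if }d_p\ne\delta_\ell;\qquad u_2^\ell\ \text{ if }d_p=\delta_\ell;\qquad
u_3^\ell\ \text{ if }s_r+d_r=0;\qquad v_1^\ell\ \text{ if }s_q+d_q\ne0.
\]
It forms a \emph{$V$-pair} with $y_{s'}$ if $s'\ne s$ or if $s$ is not $Z$-admissible.

Given $Z=\lambda$, draw a \emph{test} $T$ independently of the items and states. With probability $\pi_\lambda$ it is a $U$-test and selects a uniform $U$-pair. Otherwise it is a $V$-test and selects a uniform $V$-pair. It then selects a uniform bit position in each of the two items. Let $f$ and $g$ be the selected bits of $X$ and $Y$.

Choose the rational number $\pi_\lambda\in(0,1)$ so that, given $Z=\lambda$, the following two events are equally likely: under the $U$-coupling, $T$ is a $U$-test with both items hidden; under the $V$-coupling, $T$ is a $V$-test with both items hidden. This is possible because a pair of tags is hidden with positive probability. Let $h$ be the common probability, averaged over $Z$.

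\subsubsection{The side information}
To generate $U$, draw $(\theta,\phi)$ from the $U$-coupling, independently of $(X,Y)$, and draw a test. Then $U$ consists of
\begin{itemize}
\item $Z$, $\theta$, $\phi$, $T$ and all shown items;
\item the sum $f\oplus g$ if $T$ is a $U$-test, and the pair $(f,g)$ otherwise; and
\item the parity $a$.
\end{itemize}
Generate $V$ in the same way from fresh draws, with the $V$-coupling, with $f\oplus g$ for $V$-tests and $(f,g)$ otherwise, and with $b$ in place of $a$.

This defines $Q_\nu$. Its alphabets depend only on the rule, and its probabilities are linear in $\nu$ with rational coefficients. The transmitter sees neither the states nor the tests.

\subsubsection{Basic identities}
Put
\[
A=(Z,\theta,T,\text{shown items of }X,f),\qquad B=(Z,\phi,T,\text{shown items of }Y,g).
\]
The laws of $(X,Y,A)$ and of $(X,Y,B)$ do not depend on the coupling. Writing $\equiv$ for variables that determine each other, we have
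\begin{equation}\label{eq:equiv}
\begin{aligned}
(X,U)&\equiv(X,B,\theta),&\quad(X,V)&\equiv(X,B,b,\theta),&\quad(U,f)&\equiv(A,B,a),\\
(Y,V)&\equiv(Y,A,\phi),&(Y,U)&\equiv(Y,A,a,\phi),&(V,g)&\equiv(A,B,b).
\end{aligned}
\end{equation}
Given one state, the other is independent of $(X,Y,T)$. So the extra state in the first two columns can be dropped from a conditioning.

Every bundle has a hidden item, of which a test exposes at most one bit. Hence $a$ is uniform given $(Y,A)$, $b$ is uniform given $(X,B)$, and $H(f|U)=H(g|V)=h$. By~\eqref{eq:equiv}, $H(X|U)=h+H(X|A,a)$ and $H(Y|X,V)=H(Y|B,b)$, and symmetrically. Therefore
\begin{equation}\label{eq:balance}
R^*(Q_\nu)=h+H(X|A,a)+H(Y|B,b)=H(Y|V)+H(X|Y,U).
\end{equation}
Each entropy here is an expected number of free bits, so $R^*(Q_\nu)$ is linear in $\nu$ with rational coefficients.

\section{An Outer Bound}\label{sec:outer}

\begin{theorem}[Outer Bound]\label{thm:outer}
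For every local rule and every $\nu$, we have $R(Q_\nu)\ge R^*(Q_\nu)$. The inequality is strict unless $\nu$ is realizable.
\end{theorem}

\begin{remark}
The weak inequality is an instance of the conditionally less noisy converse of~\cite{TOW}. The new part is the condition for equality.
\end{remark}

\subsection{Proof: Theorem~\ref{thm:outer}}

\subsubsection{The slack in the converse}
Take codes with vanishing error probability, and let $M=(M_0,M_1,M_2)$. By~\eqref{eq:equiv} and Fano's inequality,
\begin{align*}
H(M)&\ge I(M;X^n|U^n)+I(M;Y^n|X^n,B^n)\\
&=I(M;X^n|U^n)+I(M;b^n|X^n,B^n)+I(M;Y^n|X^n,V^n)\\
&\ge nR^*(Q_\nu)+I(M;b^n|X^n,B^n)-o(n).
\end{align*}
This proves the weak inequality. From now on suppose that $R(Q_\nu)=R^*(Q_\nu)$, and let the sum rates tend to this value. The display and its mirror image, with~\eqref{eq:balance}, give
\begin{equation}\label{eq:secret}
I(b^n;M,X^n,B^n)=o(n),\qquad I(a^n;M,Y^n,A^n)=o(n).
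\end{equation}
Let $\bar U$ be $U$ without $a$, and let $\bar V$ be $V$ without $b$. Since $(\bar U,f)$ is a function of $(Y,A,\phi)$,
\begin{equation}\label{eq:decode}
H(f^n|M,\bar U^n)\le H(f^n|M,U^n)+I(a^n;M,Y^n,A^n)=o(n).
\end{equation}
In the same way, $H(g^n|M,\bar V^n)=o(n)$.

\subsubsection{Known and unknown items}
To pass to single letters, we reveal a sparse random sample, as in~\cite{Montanari}. Let $N\subseteq[n]$ contain each index independently with probability $\epsilon_n$, and put $W=(M,N,(X_j,Y_j)_{j\in N})$. Let $W_{-i}$ be defined in the same way from $N\setminus\{i\}$. The chain rule gives
\[
H(f^n|M,\bar U^n)\ge H(f_N|M,\bar U^n,N)\ge\epsilon_n\sum_iH(f_i|W_{-i},\bar U^n)\ge\epsilon_n\sum_iH(f_i|W,\bar U^n).
\]
Let $I$ be uniform on $[n]$ and independent of everything else. If $\epsilon_n\to0$ slowly enough, then
\begin{equation}\label{eq:pinned}
H(f_I|W,\bar U^n,I)=o(1),\qquad H(g_I|W,\bar V^n,I)=o(1).
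\end{equation}
Define the observations $O_x=(W,Y^n,A^n)$ and $O_y=(W,X^n,B^n)$. The sample has entropy $o(n)$, so~\eqref{eq:secret} gives
\begin{equation}\label{eq:secret2}
I(a^n;O_x)=o(n),\qquad I(b^n;O_y)=o(n).
\end{equation}

Put $\omega=(W,X^n,Y^n,T^n)$. It is independent of the states and has the same law under both couplings. The \emph{doubt} of an item or bit of $X_i$ is the conditional probability, given $O_x$, of the values other than the one that actually occurred. It is a function of $(\omega,\theta^n)$, and this function does not depend on the coupling. For $Y_i$ we use $O_y$, and obtain a function of $(\omega,\phi^n)$.

\begin{lemma}\label{lem:known}
There are a constant $\eta_0>0$ and a sequence $\eta=\eta_n\to0$ with the following property. Call an item \emph{known} if its doubt is at most $\eta$, and \emph{unknown} if its doubt is at least $\eta_0$. Then, w.h.p., at letter $I$:
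\begin{enumerate}
\item[(i)] every bundle contains an unknown item;
\item[(ii)] under the $U$-coupling every $U$-pair contains a known item, and under the $V$-coupling every $V$-pair does;
\item[(iii)] the actual value of each $v_2^\ell$ has conditional probability at least $\sqrt\eta$ given $O_y$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
By~\eqref{eq:secret2} and subadditivity, each parity at $I$ has conditional entropy $1-o(1)$ given $I$ and the relevant observation. So w.h.p. both of its values have conditional probability at least $1/3$. The union bound gives (i), with $1/\eta_0$ equal to three times the size of the largest bundle. Statement (iii) fails with probability at most $8|\LL|\sqrt\eta$.

For (ii), fix a $U$-test $T_0$, and let $f_0,g_0$ be the bits that it would select at letter $I$. Let $\Xi$ consist of $I$, $W$, all $\bar U_j$ with $j\ne I$, and the mark, states and shown items at $I$. Given $Z_I$, the actual test $T_I$ is independent of $(\Xi,f_0,g_0)$, and it equals $T_0$ with probability bounded away from zero. So~\eqref{eq:pinned} gives $H(f_0|\Xi,f_0\oplus g_0)=o(1)$.

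Hence the most likely value of $(f_0,g_0)$ given $(\Xi,f_0\oplus g_0)$ is w.h.p. correct. For each value of $\Xi$, this estimator has one output in $\{00,11\}$ and one in $\{01,10\}$. These two outputs agree in one coordinate. Thus $\Xi$ alone names one of the two bits and predicts its value, and the prediction is w.h.p. correct.

Now $\Xi$ is a function of $(I,O_x,\phi^n)$, and $\phi^n$ is independent of $\omega$ given $O_x$. By Markov's inequality, w.h.p. the bit $f_0$ has doubt $o(1)$ if it is the one named. Likewise $\Xi$ is a function of $(I,O_y,\theta^n)$, so the same holds for $g_0$.

Apply this to all nine choices of bits in a $U$-pair. If one item has a bit whose doubt is not small, then all three bits of the other item have small doubt. This proves (ii) for $U$-pairs if $\eta\to0$ slowly enough. For $V$-pairs, repeat the argument separately for each mark of positive probability.
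\end{IEEEproof}

\subsubsection{Targets and offsets}
Call $(i,\omega)$ \emph{regular} if, given $I=i$ and $\omega$, the statements of Lemma~\ref{lem:known} hold with probability at least $1-\eta'_n$ over the states, under each coupling. Choose $\eta'_n\to0$ so slowly that $(I,\omega)$ is w.h.p. regular. We may assume $\eta+\sqrt\eta<\eta_0$.

Fix a regular $(i,\omega)$. Let $(s,d)$ index an $x$-tag of greatest doubt at $i$, and let $s'$ index a $y$-tag of greatest doubt, with ties broken in a fixed order. These are functions of $\theta^n$ and of $\phi^n$ respectively, and w.h.p. both tags are unknown.

Under the $V$-coupling, the $V$-pairs show that w.h.p. $s'=s$, that $s$ is $Z_i$-admissible, and that
\begin{equation}\label{eq:others}
\text{every $y$-tag at $i$ other than $y_{s'}$ is known.}
\end{equation}
Under the $U$-coupling, the $U$-pairs show that w.h.p. $s'=s+d$. Apply Lemma~\ref{lem:dictator} to each component $p\in\PP$. We obtain $\sigma_p(i)\in[n]$ and $c_p(i)\in G$, depending on $\omega$ but not on the states, such that w.h.p.
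\begin{equation}\label{eq:pointer}
s_p=t_{\sigma_p(i)}+c_p(i),\qquad d_p=\rho_{\sigma_p(i)},\qquad s'_p=t'_{\sigma_p(i)}+c_p(i).
\end{equation}
The error terms are uniform over regular pairs. The right sides involve at most $|\PP|$ letters. So, for large $n$,
\begin{equation}\label{eq:admissible}
\big(t_{\sigma_p(i)}+c_p(i)\big)_{p\in\PP}\ \text{ is $Z_i$-admissible for \emph{every} }t\in G^n.
\end{equation}
For irregular pairs, put $\sigma_p(i)=i$ and $c_p(i)=0$.

\subsubsection{Targets avoid small sets}
We claim that if $J=J(\omega)\subseteq[n]$ and $\EE|J|=o(n)$, then w.h.p. $\sigma_p(I)\notin J$.

Obtain $\phi_*^n$ from $\phi^n$ by resampling the states in $J$. Then $(\omega,\phi_*^n)$ has the law of $(\omega,\phi^n)$. The variable $\Delta=(J,(\phi_{*j},Y_j)_{j\in J})$ has entropy $o(n)$. An observer with $(O_y,\Delta)$ can form the observation $O_y$ for both state sequences. The observer thus has two conditional laws for each $y$-tag at $I$.

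Call a value of a tag \emph{likely} if one of these laws gives it probability at least $1-\eta$. If every $y$-tag at $I$ has a likely value, the observer picks one for each tag and announces the resulting parity. A given tag has a wrong likely value with probability at most $2\eta$, so a wrong announcement has probability $o(1)$. But by~\eqref{eq:secret2}, the parity has conditional entropy $1-o(1)$ given $(O_y,\Delta,I)$. Therefore an announcement is made with probability $o(1)$.

Now suppose that $(I,\omega)$ is regular and $\sigma_p(I)\in J$. By~\eqref{eq:pointer}, with conditional probability at least $1-1/|G|-o(1)$ we have $s'(\phi^n)\ne s'(\phi_*^n)$, and~\eqref{eq:others} holds for both sequences. Every tag is then known under one of the two sequences, and an announcement is made. The claim follows.

\subsubsection{The relations hold}
Fix $\ell=(p,q,r)$, and drop the superscript $\ell$ from the items. Suppose that $(i,\omega)$ and $(j,\omega)$ are regular, where $j=\sigma_p(i)$. We show that~\eqref{eq:compose} holds at $i$ when $n$ is large.

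By Lemma~\ref{lem:known}, the list of $U$-pairs and~\eqref{eq:pointer}, each of the following holds for all but a fraction $o(1)$ of the sequences $\phi^n$.
\begin{enumerate}
\item[(a)] If $\rho'_j=\delta_\ell$ and $t'_{\sigma_r(i)}+c_r(i)=0$, then $u_2(i)$ and $u_3(i)$ are known, and so $u_1(i)$ is unknown.
\item[(b)] If $t'_{\sigma_q(j)}+c_q(j)\ne0$, then $v_1(j)$ is known.
\item[(c)] If $\rho'_j\ne\delta_\ell$, then $u_1(i)$ is known.
\item[(d)] The actual value of $v_2(j)$ has conditional probability at least $\sqrt\eta$.
\end{enumerate}
Suppose that~\eqref{eq:compose} fails. Then the hypotheses of (a) and (b) hold together for a fraction at least $1/(|D||G|^2)$ of the sequences. For such a sequence $\phi^n$, let $\phi_\circ^n$ be obtained by changing $\rho'_j$ from $\delta_\ell$ to $\delta_0$. This map is injective. So we can choose $\phi^n$ such that (a) and (b) hold at $\phi^n$, while (c) and (d) hold at $\phi_\circ^n$.

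Fix these two sequences, and consider events for a fresh copy $\omega'$ of $\omega$. Let $E$ and $E_\circ$ be the events that $\omega'$ gives the same observation $O_y$ as $\omega$, at $\phi^n$ and at $\phi_\circ^n$ respectively. Let $E_1$ and $E_2$ be the events that it gives the same value of $v_1(j)$ and of $v_2(j)$ respectively. Let $E_u$ be the event that it gives a different value of $u_1(i)$.

The change from $\delta_\ell$ to $\delta_0$ shows $v_1(j)$, hides $v_2(j)$, and affects no other item. Hence $E\cap E_1=E_\circ\cap E_2$, and
\[
\eta_0\le\Pr[E_u|E]\le\Pr[E_1^c|E]+\Pr[E_u|E_\circ\cap E_2]
\le\eta+\frac{\Pr[E_u|E_\circ]}{\Pr[E_2|E_\circ]}\le\eta+\sqrt\eta.
\]
This is a contradiction.

\subsubsection{Extracting a structure}
Apply the claim of Step 4 to the set $J(\omega)$ of irregular indices. We can then fix, for each $n$, a value of $\omega$ with two properties. First, the frequencies of the marks $Z_i$ tend to $\nu$. Second, for almost all $i$ (that is, all but $o(n)$), the index $i$ and all its targets are regular. So~\eqref{eq:compose} holds at almost all $i$, for every relation.

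A tag $x_{s,d}(i)$ with $s_e\ne t_i$ is shown and has doubt zero. So~\eqref{eq:pointer} forces $\sigma_e(i)=i$ and $c_e(i)=0$ at regular $i$. By Lemma~\ref{lem:round}, there is an action on $[n]$ with $\sigma_w(i)=wi$ for almost all $i$. Put $\mu=c_{\tilde e}$. The relations $(w,e,w)$, $(\tilde e,e,e)$ and $(w,\tilde e,\tilde w)$ give, in turn and for almost all $i$,
\[
c_w(i)=0;\qquad\sigma_{\tilde e}(i)=i;\qquad\sigma_{\tilde w}(i)=wi,\quad c_{\tilde w}(i)=\mu(wi).
\]
By~\eqref{eq:admissible}, the vector with $s_w=t_{wi}$ and $s_{\tilde w}=t_{wi}+\mu(wi)$ is then $Z_i$-admissible for every $t$. If $\mu(wi)=\mu(i)$, admissibility gives $t_{wi}=t_i$ for every $t$, so $wi=i$. The converse is trivial.

Color each $i$ by the first component of $\mu(i)$, or arbitrarily if $\mu(i)\notin C\times[|K|]$. Then almost every $i$ is good and has mark $Z_i$. So $\nu$ is realizable.\hfill$\blacksquare$

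\section{An Inner Bound}\label{sec:inner}

\begin{theorem}[Inner Bound]\label{thm:inner}
If $\nu$ is realizable, then $R(Q_\nu)\le R^*(Q_\nu)$.
\end{theorem}

\begin{remark}\label{rem:HB}
The proof of Theorem~\ref{thm:outer} uses reliability only through $H(X^n|M,U^n)+H(Y^n|M,V^n)=o(n)$. Vanishing Hamming distortion also implies this. So all our theorems apply to the Heegard-Berger rate-distortion function~\cite{HB} at distortion $(0,0)$.
\end{remark}

\subsection{Proof: Theorem~\ref{thm:inner}}

\subsubsection{Code construction}
Fix $\epsilon>0$. Take a structure in which at most a fraction $\epsilon$ of the points are not good, and whose mark frequencies are within $\epsilon$ of $\nu$ in $\ell_1$. Let $S$ be a disjoint union of many copies of it, and let $k=|S|$.

Given $Z^k$, identify $[k]$ with $S$ so that as many marks as possible agree. Call a letter \emph{faulty} if its point is not good or has the wrong mark. With enough copies, the expected number of faulty letters is at most $2\epsilon k$.

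The graph that joins $i$ to each $wi\ne i$, $w\in K$, has degree less than $|K|$. Color it properly with $|K|$ colors, and let $\mu(i)\in C\times[|K|]$ be the pair of colors of $i$. Put
\[
\sigma_w(i)=\sigma_{\tilde w}(i)=wi,\qquad c_w(i)=0,\qquad c_{\tilde w}(i)=\mu(wi),\qquad c(i)=(c_p(i))_{p\in\PP}.
\]
Then~\eqref{eq:compose} holds everywhere, and~\eqref{eq:admissible} holds at every letter that is not faulty.

For all $i$, $s$, $d$ and $\ell$, form the following \emph{classes} of items, where $\ell=(p,q,r)$ in the second line:
\begin{gather*}
\{x_{s,d}(i)\}\cup\{x^p_{s-c(i),d}(\sigma_p(i)):p\in\PP\},\qquad
\{y_s(i)\}\cup\{y^p_{s-c(i)}(\sigma_p(i)):p\in\PP\},\\
\{u_1^\ell(i),\,v_1^\ell(\sigma_p(i)),\,z^\ell_{1,c_r(i)}(\sigma_r(i))\},\qquad
\{u_2^\ell(i),\,v_2^\ell(\sigma_p(i))\},\qquad
\{u_3^\ell(i),\,z^\ell_{2,c_r(i)}(\sigma_r(i))\}.
\end{gather*}
They are disjoint because each $\sigma_p$ is a permutation. Every remaining item forms a class by itself. Let $W_X$ list the modulo-two differences of items within each class of $X^k$. Define $W_Y$ in the same way, and put $W=(W_X,W_Y)$. Given $Z^k$ and $W$, each class has three free bits, and these are uniform and independent.

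\subsubsection{Decoding the tests}
Call a class \emph{dark} if all its items are hidden. At letter $i$, exactly one $x$-tag and one $y$-tag have dark classes, namely those given by~\eqref{eq:pointer}.

The class of $u_1^\ell(i)$ is dark exactly when $\rho'_{\sigma_p(i)}=\delta_\ell$ and $t'_{\sigma_r(i)}+c_r(i)=0$. The class of $u_2^\ell(i)$ is dark exactly when the first of these conditions fails, and that of $u_3^\ell(i)$ exactly when the second fails. By~\eqref{eq:compose}, the class of $v_1^\ell(i)$ contains $z^\ell_{1,c_q(i)}(\sigma_q(i))$. So it can be dark only when $t'_{\sigma_q(i)}+c_q(i)=0$.

It follows that under the $U$-coupling no $U$-pair has two dark classes. Under the $V$-coupling the same is true of $V$-pairs, except at faulty letters. A receiver that has $W$ knows every class that is not dark, and then $f\oplus g$ gives it both tested bits. Hence
\begin{equation}\label{eq:resolved}
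H(f^k|W,U^k)=0,\qquad H(g^k|W,V^k)\le2\epsilon k.
\end{equation}

Every bundle has an item with a dark class. A class has at most two items that can be tested, so one of its three free bits is never tested. No class has more than one item that belongs to a bundle. Thus each parity involves a free bit that occurs in no shown item, no test and no other parity. Consequently
\begin{equation}\label{eq:indep}
I(a^k;W_X,A^k)=I(b^k;W_Y,B^k)=0.
\end{equation}

\subsubsection{The rate}
By~\eqref{eq:equiv}, \eqref{eq:resolved} and~\eqref{eq:indep},
\begin{align*}
H(W|U^k)+H(X^k|W,U^k)&=H(X^k|U^k)+H(W_Y|B^k)=H(X^k|U^k)+H(W_Y|B^k,b^k),\\
H(Y^k|W,V^k)&\le2\epsilon k+H(Y^k|W_Y,B^k,b^k).
\end{align*}
The right sides add up to $k(R^*(Q_\nu)+2\epsilon)$. By symmetry and~\eqref{eq:balance}, the same bound on the total holds with $H(W|V^k)$ in place of $H(W|U^k)$. Lemma~\ref{lem:inner} gives $R(Q_\nu)\le R^*(Q_\nu)+2\epsilon$.\hfill$\blacksquare$

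\section{Two Families of Sources}\label{sec:families}

By Theorems~\ref{thm:outer} and~\ref{thm:inner}, $R(Q_\nu)=R^*(Q_\nu)$ if and only if $\nu$ is realizable. It remains to choose the rules.

\subsection{$\RR$ has No Finite-Letter Formula}

Fix the source alphabets. A \emph{finite-letter formula} may use the entries of $Q$, finitely many real variables and constants, and finitely many auxiliary distributions on finite sets of fixed size. It combines these by arithmetic, entropies, inequalities, logical connectives and quantifiers. This covers nested minima and maxima, unions, intersections, closures and convex hulls, over blocks of any fixed length.

\begin{theorem}\label{thm:formula}
There are sources $Q^{(\tau)}$, $0\le\tau\le1$, on fixed finite alphabets, whose probabilities are polynomials in $\tau$ of degree at most two with rational coefficients, such that $R(Q^{(\tau)})\ge R^*(Q^{(\tau)})$, with equality if and only if $\tau\in\{0,1,\frac12,\frac13,\ldots\}$. On these alphabets, neither $R$ nor $\RR$ is given by a finite-letter formula.
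\end{theorem}

The \emph{grid rule} has generators $\sh$ and $\sv$. A color is four bits $(\alpha,\beta,\gamma,\psi)$, and its mark is $\alpha+\alpha\beta\in\{0,1,2\}$. A point $i$ is good if, with integer arithmetic,
\begin{gather*}
\sh\sv i=\sv\sh i,\quad\alpha(\sv i)=\alpha(i),\quad\beta(\sh i)=\beta(i),\quad\gamma(\sh\sv^{-1}i)=\gamma(i),\quad\alpha(i)+\beta(i)+\gamma(i)\ne2,\\
\psi(\sh i)-\psi(i)=\gamma(\sh i)-\alpha(\sh i),\qquad\psi(\sv i)-\psi(i)=\gamma(\sv i)-\beta(\sv i).
\end{gather*}
Put $\nu_\tau=(1-\tau,\tau-\tau^2,\tau^2)$.

The \emph{$k$-grid} is $\ZZ_k^2$, with $\sh$ and $\sv$ adding one to $x$ and $y$ respectively. Its bits $\alpha$, $\beta$ and $\gamma$ indicate $x\equiv0$, $y\equiv0$ and $x+y\equiv0$. The bit $\psi$ is the carry $1[x+y\ge k]$, for $0\le x,y<k$. Every point is good, and the mark frequencies are $\nu_{1/k}$. A single point with all bits zero realizes $\nu_0$.

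\begin{lemma}\label{lem:grid}
If a sequence of structures realizes $\nu_\tau$ with $\tau>0$, then $\tau=1/k$ for an integer $k$. Moreover, for any fixed window in $\ZZ^2$ and all but a vanishing fraction of points $i$, the pattern $(x,y)\mapsto(\alpha,\beta,\gamma)(\sh^x\sv^yi)$ on the window is a translate of the pattern of the $k$-grid.
\end{lemma}

\begin{IEEEproof}
Color $(x,y)$ by the color of $\sh^x\sv^yi$, for a uniform point $i$. The generators are permutations, so w.h.p. all points within any fixed distance of $i$ are good. Hence every subsequential limit is a translation-invariant random coloring of $\ZZ^2$ that obeys the rule.

In such a limit, $\alpha$, $\beta$ and $\gamma$ indicate $x\in S_1$, $y\in S_2$ and $x+y\in S_3$, for random sets $S_j\subseteq\ZZ$. By invariance, each set is almost surely empty or infinite. Summing the equations for $\psi$ along rows and columns shows that either all three are empty or all three are infinite.

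In the second case, translate so that $0\in S_1\cap S_2$. Any two of $x\in S_1$, $y\in S_2$ and $x+y\in S_3$ imply the third. So the three sets are equal and closed under differences. They are therefore $k\ZZ$, for a random $k$. Put $k=\infty$ in the empty case. Invariance gives $\EE[1/k]=\Pr[\alpha=1]=\tau$ and $\EE[1/k^2]=\Pr[\alpha=\beta=1]=\tau^2$. So $1/k=\tau$ almost surely, which proves both claims.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:formula}]
Take $Q^{(\tau)}=Q_{\nu_\tau}$ for the grid rule. The first assertion follows from Theorems~\ref{thm:outer} and~\ref{thm:inner} and Lemma~\ref{lem:grid}.

By Wilkie's theorem~\cite{Wilkie}, every subset of $\mathbb R$ that is first-order definable with parameters in $(\mathbb R,+,\times,<,\exp)$ is a finite union of points and intervals. Entropy is definable in this structure. A finite-letter formula for $R$ or $\RR$ would therefore make the set $\{0,1,\frac12,\frac13,\ldots\}$ such a union, which it is not.
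\end{IEEEproof}

\begin{remark}
An achievable sum rate given by a finite-letter formula can equal $R^*(Q^{(\tau)})$ for only finitely many $\tau$, by the same argument. So it is strictly suboptimal for $Q^{(1/k)}$ for all large $k$. This applies to the bounds of~\cite{TGCK,HB} and to their extensions to any fixed block length.
\end{remark}

\subsection{$\RR$ is Not Computable}

\begin{theorem}\label{thm:halt}
There are fixed finite alphabets and an algorithm that maps each Turing machine $\TM$ to a rational source $Q_\TM$ on these alphabets such that $R(Q_\TM)\ge R^*(Q_\TM)$, with equality if and only if $\TM$ halts. Consequently, no algorithm that is given a rational source $Q$ on these alphabets can approximate $R(Q)$ to a prescribed accuracy, or even list lower bounds whose supremum is always $R(Q)$.
\end{theorem}

We use the following result. In the language of its authors, the condition says that a subgroup test has sofic value one.

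\begin{lemma}[\cite{BCLV,BCV}]\label{lem:BCLV}
From a Turing machine $\TM$ one can compute a finitely generated free group, a ball $K_\TM$ in it, and a family of accepted subsets of $K_\TM$ with the following property. The machine halts if and only if there are finite actions in which $\{w\in K_\TM:wi=i\}$ is accepted for a fraction of points $i$ arbitrarily close to one.
\end{lemma}

The group in Lemma~\ref{lem:BCLV} grows with $\TM$. To keep the alphabets fixed, we simulate all these tests by one rule and encode $\TM$ in $\nu$. We use the standard embedding of a computation in a tiling~\cite{Berger}.

\subsection{Proof: Theorem~\ref{thm:halt}}

\subsubsection{The program}
Write acceptance as a conjunction of disjunctive clauses in the statements ``$wi=i$'', $w\in K_\TM$. Make a table with one row for each $w\in K_\TM$, followed by a final row. Its entries are sets of \emph{flags}, and its columns are of two kinds.
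\begin{itemize}
\item Each triple $(w_1,w_2,w_3)$ in $K_\TM$ with $w_3=w_2w_1$ has a column, with flag $j$ in row $w_j$ for $j=1,2,3$.
\item Each clause has a column. It has flag $+$ in row $w$ if the clause contains ``$wi=i$'', flag $-$ in row $w$ if it contains the negation, and flag $!$ in the final row.
\end{itemize}
Encode the table effectively by a positive integer $k'$.

Fix one deterministic machine $\mathsf P$, independent of $\TM$, that behaves as follows. It starts at cell $0$ of a one-way tape that has ones exactly at the multiples of $k'$. It reads $k'$. For each row of the table in turn, it places that row on an otherwise empty track and visits a distinguished state once. It then stays put forever.

Compute a multiple $k$ of $k'$ that exceeds both the width of the table and the running time of $\mathsf P$ plus one. Let $y_w<k$ be the time of the visit for row $w$.

\subsubsection{The rule}
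The generators are $\sh,\sv,\sg_0,\ldots,\sg_3$. A color consists of a coarse grid color $(\alpha,\beta,\gamma,\psi)$, a fine grid color $(\alpha',\beta',\gamma',\psi')$, a tape cell of $\mathsf P$ (with the machine state, if the head is there), and two bits $\chi_1,\chi_2$. Its mark is the pair of grid marks. A point $i$ is good if the following conditions hold.
\begin{enumerate}
\item[(R1)] Both grid colors obey the grid rule at $i$, and $\alpha(i)\le\alpha'(i)$.
\item[(R2)] If $\beta(i)=1$, the cell is an initial cell with input $\alpha'(i)$. It holds the left-end marker and the head in its start state exactly when $\alpha(i)=1$. If $\beta(i)=0$, the cell follows by one step of $\mathsf P$ from the cells at $\sh^j\sv^{-1}i$, $j=-1,0,1$.
\item[(R3)] $\chi_1(\sh i)=\chi_1(i)$. If the head is at $i$, then $\chi_1(i)$ indicates the distinguished state. The \emph{flags of $i$} are those on its track if $\chi_1(i)=1$, and there are none otherwise.
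\item[(R4)] Each $\sg_ji$ has the coarse color of $i$. Also $\sg_0\sh i=\sh\sg_0i$, $\sg_j\sv i=\sv\sg_ji$ for $j=1,2,3$, and $\sg_3i=\sg_2\sg_1i$.
\item[(R5)] If $i$ has flag $j\in\{1,2,3\}$, then $\sg_ji=\sg_0i$.
\item[(R6)] $\chi_2(i)=1$ exactly when at least one of the following holds: $\beta(i)=0$ and $\chi_2(\sv^{-1}i)=1$; $i$ has flag $+$ and $\sg_0i=i$; $i$ has flag $-$ and $\sg_0i\ne i$. If $i$ has flag $!$, then $\chi_2(i)=1$.
\end{enumerate}
This is a local rule, and it does not depend on $\TM$. Let $\nu_\TM$ be the distribution of marks on $\ZZ_k^2$, colored by the $k$-grid and by the periodic extension of the $k'$-grid. Put $Q_\TM=Q_{\nu_\TM}$. We show that $\nu_\TM$ is realizable if and only if $\TM$ halts.

\subsubsection{If $\TM$ halts}
Take an action on a finite set $S_0$ from Lemma~\ref{lem:BCLV}, and let $S=S_0\times\ZZ_k^2$. Let $\sh$ and $\sv$ act on the second factor. Each $\sg_j$ acts only on the first factor: $\sg_0$ acts as $w$ at height $y_w$, and $\sg_1,\sg_2,\sg_3$ act as $w_1,w_2,w_3$ in the column of $(w_1,w_2,w_3)$. Elsewhere they act as the identity.

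Color $S$ with the two grids and the computation of $\mathsf P$, and define $\chi_1$ and $\chi_2$ by (R3) and (R6). The marks have frequencies $\nu_\TM$. The only condition that can fail is the one at flag $!$, and it fails only above points of $S_0$ that are not accepted. So $\nu_\TM$ is realizable.

\subsubsection{If $\nu_\TM$ is realizable}
Take a realizing sequence, and call a point with $\alpha=\beta=1$ a \emph{corner}. The corners form a fraction $k^{-2}+o(1)$ of the points. By Lemma~\ref{lem:grid}, all points within any fixed distance of almost every corner $i$ are good, and they see coarse and fine grids of periods $k$ and $k'$.

Since $\alpha\le\alpha'$, the row through such a corner holds the correct initial tape, repeated with period $k$. By (R2), (R3) and induction on $y$, the points $\sh^x\sv^yi$, $0\le x,y<k$, carry the computation of $\mathsf P$ and the flags of the table.

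For $0\le x,y<k$ and $j=1,2,3$, define the permutations
\[
P_y=\sv^{-y}\sg_0\sv^y,\qquad P^j_x=\sh^{-x}\sg_j\sh^x.
\]
By (R4), $\sg_0$ preserves the pattern of $(\alpha,\gamma)$ along a row, and $\sg_j$ preserves that of $(\beta,\gamma)$ along a column. Either pattern determines both coordinates modulo $k$. So $P_y$ and $P_x^j$ map almost every corner to a corner. The relations in (R1) and (R4) give, for almost every corner $i$,
\[
\sg_0\sh^x\sv^yi=\sh^x\sv^yP_yi,\qquad\sg_j\sh^x\sv^yi=\sh^x\sv^yP_x^ji,\qquad P_x^3i=P_x^2P_x^1i.
\]

Put $\sigma_w=P_{y_w}$. In the column $x$ of $(w_1,w_2,w_3)$, condition (R5) gives $P_x^j=\sigma_{w_j}$ on almost every corner. These maps are injective, so $\sigma_{w_2w_1}=\sigma_{w_2}\sigma_{w_1}$ on almost every corner. Taking $w_1=w_2=e$ shows that $\sigma_e$ fixes almost every corner. Redefine $\sigma_w$ arbitrarily where it leaves the set of corners. Lemma~\ref{lem:round} then gives an action on the corners that agrees with the $\sigma_w$ almost everywhere.

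Finally, $\sg_0$ fixes $\sh^x\sv^{y_w}i$ exactly when $\sigma_wi=i$. So (R6) says that every clause holds at almost every corner. By Lemma~\ref{lem:BCLV}, $\TM$ halts.

\subsubsection{Consequences}
Theorems~\ref{thm:outer} and~\ref{thm:inner} now give the first assertion. The rational number $R^*(Q_\TM)$ is computable from $\TM$. Suppose an algorithm listed lower bounds with supremum $R(Q_\TM)$. One of them would exceed $R^*(Q_\TM)$ exactly when $\TM$ does not halt. Running this algorithm alongside $\TM$ would decide the halting problem. An approximation algorithm would supply such a list.\hfill$\blacksquare$

\section{Conclusion}\label{sec:conclusion}

For a class of sources, we determined exactly when the sum rate $H(X|U)+H(Y|X,V)$ is achievable on the Gray-Wyner network with side information. It follows that, even on fixed alphabets, $\RR$ has no finite-letter formula and cannot be computed. No computable refinement of the outer bound of~\cite{TGCK} can therefore be tight for all sources.

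Our alphabets are very large, and the results say nothing about binary sources or about side information known to the transmitter. Theorem~\ref{thm:halt} concerns $R$ as a function of $Q$. We do not know whether a single rational source can have a minimum rate that is an uncomputable real number.

\end{document}
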